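\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ev}{\operatorname{ev}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}{Definition}[section]

\begin{document}
\title{Global Centralizer Rigidity for Weyl Chamber Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free cocompact lattice in a simple Lie group $G$ of real rank $k\ge2$. We show that a volume-preserving $\R^k$-action with one Anosov element, on a manifold homotopy equivalent to $\Gamma\backslash G/M$, is smoothly conjugate to a Weyl chamber flow unless a hyperplane of $\R^k$ has zero drift in $\Gamma$. No closeness to the model is assumed, and $G$ need not be split. We deduce a non-perturbative centralizer rigidity theorem. For Zariski dense representations of the fundamental group of an arbitrary closed manifold, we also obtain a sharp dimension bound and an arithmeticity theorem.
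\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\mathcal Z^\infty(f)$ for the group of smooth diffeomorphisms commuting with $f$. The centralizer rigidity program \cite{DWX,DWWX} predicts that a partially hyperbolic map with enough symmetries is algebraic. Z.~W.~Wang \cite{W} proved this for small perturbations of generic elements of split Weyl chamber flows. On tori and nilmanifolds one can dispense with smallness: by Rodriguez Hertz and Z.~Wang \cite{RW}, an abelian action with one Anosov element is smoothly affine if its action on the fundamental group has no rank one factor. This paper proves a global theorem of that kind for quotients of simple Lie groups.

Throughout, $G$ is a connected simple real Lie group with trivial center and real rank $k\ge2$. Let $G=KAN$ be an Iwasawa decomposition, $\mathfrak a=\operatorname{Lie}A$ and $M=Z_K(A)$. For a torsion-free cocompact lattice $\Gamma$, the \emph{Weyl chamber flow} is the right action of $A$ on
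\[
X_\Gamma=\Gamma\backslash G/M,
\]
or its lift to a connected finite cover.

An \emph{Anosov action} is a locally free $C^\infty$ action $\alpha$ of $\R^m$ on a closed connected manifold $V$ such that at least one element is normally hyperbolic to the orbit foliation. All our actions preserve a smooth positive probability measure $\mu$. Conjugacies are understood up to a linear isomorphism of the acting groups.

A connected group acts trivially on $\pi_1V$, so we measure instead how fast its orbits travel in $\pi_1V$. Given a homomorphism $\rho:\pi_1V\to G$, choose a continuous $\rho$-equivariant map $\phi:\tilde V\to G/K$, and lift $\alpha$ to $\tilde V$.

\begin{defi}
The \emph{drift} of $t\in\R^m$ is the almost everywhere constant limit
\[
\ell(t)=\lim_{n\to\infty}\frac1n\,d\big(\phi(x),\phi(\alpha(nt)x)\big).
\]
It is a seminorm (Section~\ref{flat}). The \emph{drift rank} is the codimension of its kernel.
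\end{defi}

The Weyl chamber flow has drift rank $k$. The drift rank is at least $2$ whenever $\phi$ maps the orbits of some $2$-plane quasi-isometrically into $G/K$.

\begin{thm}\label{main}
Let $\dim V\le\dim X_\Gamma$ and let $\rho:\pi_1V\to\Gamma$ be surjective; for instance, let $V$ be homotopy equivalent to $X_\Gamma$. Then every volume-preserving Anosov $\R^k$-action on $V$
\begin{itemize}
\item either has drift rank at most $1$,
\item or is $C^\infty$ conjugate to the Weyl chamber flow on a finite cover of $X_\Gamma$.
\end{itemize}
\end{thm}

The first alternative does occur. For $G=\mathrm{SL}_3\R$ we have $\dim X_\Gamma=8$. Take the product of the geodesic flows of a closed hyperbolic $3$-manifold and a hyperbolic surface of large genus, and let $\rho$ factor through a free quotient of the surface group.

For a single diffeomorphism we obtain the following.

\begin{thm}\label{cent}
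Let $V$ be homotopy equivalent to $X_\Gamma$, and let $f\in\mathrm{Diff}^\infty(V)$ be partially hyperbolic with $k$-dimensional center. Suppose that $\mathcal Z^\infty(f)$ contains a locally free $\R^k$-action, and that $f$ and this action preserve $\mu$. Then
\begin{itemize}
\item either this action has drift rank at most $1$,
\item or a power of $f$ is $C^\infty$ conjugate to an element of a Weyl chamber flow.
\end{itemize}
\end{thm}

If $f$ is accessible and preserves $\mu$, then any faithful $\R^k$-action commuting with $f$ is locally free \cite{DWWX}. It also preserves $\mu$, because its Jacobians are continuous $f$-invariant functions.

Both theorems come from a statement in which the image of $\rho$ need not even be discrete.

\begin{thm}\label{gen}
Let $\alpha$ be a volume-preserving Anosov $\R^m$-action on $V$. Let $\rho:\pi_1V\to G$ have Zariski dense image and drift rank at least $2$. Then
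\begin{equation}\label{bound}
\dim V-m\ \ge\ \dim G/MA .
\end{equation}
Suppose that equality holds.
\begin{enumerate}
\item If $\rho(\pi_1V)$ is a torsion-free cocompact lattice $\Gamma$, then a subspace of $\R^m$ of dimension $m-k$ acts through a free action of a torus $T$. The induced action on $V/T$ is $C^\infty$ conjugate to the Weyl chamber flow on a finite cover of $X_\Gamma$.
\item If $m=k$ and the drift rank is $k$, then $\rho(\pi_1V)$ is a cocompact lattice.
\end{enumerate}
\end{thm}

In case (2) the lattice is arithmetic by Margulis's theorem, and (1) applies to a finite cover of $V$.

\subsection{Earlier work and remaining questions}

Katok and Spatzier \cite{KS3} proved local rigidity of Weyl chamber flows. The centralizer theorems of \cite{W}, and their extensions to twisted flows \cite{W2} and to non-generic elements \cite{WW}, are also perturbative. Theorem~\ref{cent} is a global counterpart of Conjecture~3 of \cite{DWWX}. It does not contain the local theorem of \cite{W}, which needs no invariant volume and only a two-dimensional centralizer.

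The global classifications of Kalinin--Spatzier \cite{KaS}, Spatzier--Vinhage \cite{SV} and Damjanovi\'c--Spatzier--Vinhage--Xu \cite{DSVX} make no assumption on the manifold. They assume instead a dense set of normally hyperbolic elements, together with one-dimensional coarse Lyapunov foliations or invariant conformal structures. We assume none of these. Our hypotheses are closer to those of \cite{RW}, and of Ghys's theorem on Anosov flows on circle bundles \cite{Gh}. A basic difference from \cite{RW} is that there is no Franks--Manning theorem here, so the topological conjugacy must itself be produced from higher rank.

We do not decide whether drift rank at most $1$ can occur on $X_\Gamma$ itself, nor whether the invariant volume is needed.

\subsection{Plan of the proof}

Oseledets' theorem gives measurable equivariant maps from $\tilde V$ to flag varieties of $G$ (Section~\ref{prelim}). In Section~\ref{nondeg} we show that they give no mass to proper subvarieties and take values in the full flag variety.

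In Section~\ref{leaf} we compare two ways of crossing a stable manifold. This gives a Lie group acting on almost every coarse Lyapunov leaf and covering all translations of a root group. The bound \eqref{bound} follows, and in the case of equality the boundary maps are smooth on these leaves. The argument is modelled on the high entropy method \cite{EK} and on the transitive leafwise groups of \cite{KS3,KK}.

Section~\ref{cont} passes from measurable to uniform information. A cross ratio of the boundary maps turns out to equal a H\"older cross ratio built from the stable Jacobian. The first has finite rank, in the spirit of \cite{La}, and this forces the boundary maps to be H\"older. A volume count then shows that they are local coordinates on the space of orbits.

In Section~\ref{rigid} we obtain a H\"older conjugacy and prove that it is smooth. The use of exponential mixing along Weyl chamber walls comes from \cite{FKS,RW}, but we never need to cross a wall.

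\section{Preliminaries}\label{prelim}

Until Section~\ref{final}, $\alpha$ and $\rho$ are as in Theorem~\ref{gen}.

\subsection{Anosov actions}

Fix an Anosov element $f=\alpha(a_0)$, with bundles $E^s,E^u$ and strong foliations $W^s,W^u$. The measure $\mu$ is ergodic for $\alpha$ \cite{PS}. Every point lies in a \emph{product box}, with bi-H\"older coordinates $(u,s,t)$ in which $\mu$ is equivalent to $du\,ds\,dt$. The weak stable plaques are $\{u=\mathrm{const}\}$ and the weak unstable plaques are $\{s=\mathrm{const}\}$.

By the theorems of Lusin and Birkhoff, every measurable section of a bundle over $V$ has the following property.
\begin{itemize}
\item[(H)] There is a conull set any two of whose points return simultaneously, infinitely often under $f$, to a compact set on which the section is continuous. The same holds for $f^{-1}$.
\end{itemize}

\subsection{The flat bundle}\label{flat}

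The point $\phi(x)$ defines a Euclidean norm $\|\cdot\|_x$ on $\g$. The higher rank Oseledets theorem \cite[Theorem 2.4]{BRW} gives a measurable splitting $\g=\bigoplus_\omega\g_\omega(x)$, for $x\in\tilde V$, such that
\[
\log\|v\|_{\alpha(t)x}=\omega(t)+o(|t|)\qquad(0\ne v\in\g_\omega(x)).
\]
The splitting is $\alpha$-invariant and $\rho$-equivariant. The bracket is uniformly bounded, so the splitting is a Lie algebra grading. It is therefore defined by commuting hyperbolic elements of $\g$, which can be conjugated into $\mathfrak a$.

By ergodicity we get a linear map $\Lambda:\R^m\to\mathfrak a$ and an $\alpha$-invariant, $\rho$-equivariant measurable map
\[
\eta:\tilde V\to G/L,\qquad L=Z_G(\Lambda\R^m),
\]
such that $\g_\omega(x)=\Ad(g)\g_\omega$ for $g\in\eta(x)$. Here
\[
\g_\omega=\{v:[\Lambda t,v]=-\omega(t)v\text{ for all }t\}.
\]
We call $g\in\eta(x)$ a \emph{frame} at $x$. We have $\ell(t)=\|\Lambda t\|$, so the drift rank is the rank of $\Lambda$.

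Call $a\in\R^m$ \emph{regular} if no nonzero Lyapunov functional of this bundle or of $TV$ vanishes at $a$. We may take $a_0$ regular. Put $\n_a=\bigoplus_{\omega(a)<0}\g_\omega$ and $N_a=\exp\n_a$. For regular $a$, the normalizer of $\n_a$ is the parabolic subgroup $P_a=LN_a$. The \emph{boundary map}
\[
\xi_a(x)=\eta(x)P_a
\]
records the vectors that decay exponentially along the forward $a$-orbit of $x$. Hence it takes the same value at any two regular points of a stable manifold $W^s_a$ of $\alpha(a)$. We write $N^-,P^-,\xi^-$ when $a=a_0$, and $N^+,P^+,\xi^+$ when $a=-a_0$.

If $\Lambda b\ne0$, then
\begin{equation}\label{span}
\bigoplus_{\omega(b)=0}\g_\omega=\sum_{\omega(b)=-\omega'(b)>0}[\g_\omega,\g_{\omega'}].
\end{equation}
Indeed, the right side and the $\g_\omega$ with $\omega(b)\ne0$ span a nonzero ideal.

\subsection{Coarse Lyapunov leaves}\label{pesin}

Fix a $2$-plane $\Pi\ni a_0$ on which $\Lambda$ is injective. The nonzero Lyapunov functionals of the two bundles determine finitely many \emph{rays} in $\Pi^*$. An \emph{arc} is a set of consecutive rays lying in an open half-plane. An example is $I(a)=\{\chi:\chi(a)<0\}$, for regular $a\in\Pi$.

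Every arc has the form $J=I(a)\cap I(a')$. It determines a sum $E^J$ of Oseledets spaces and a group $N_J=N_a\cap N_{a'}$. It also determines leaves $W^J(x)$ tangent to $E^J$, namely the stable manifolds of $a'$ inside $W^s_a(x)$; see \cite[Proposition 4.5]{BRW} and \cite{BP}. These are injectively immersed smooth Euclidean spaces, contracted by every regular $a$ with $J\subset I(a)$. The size and $C^l$ norms of local leaves vary subexponentially along orbits.

We use the following version of nonstationary normal form theory \cite{KSa}. A proof is given in Appendix~\ref{app}.

\begin{prop}\label{nf}
There is an invariant conull set $\Omega$ of regular points such that the following hold for every $x\in\Omega$, ray $\chi$ and arc $J$.
\begin{enumerate}
\item $\Omega$ has full leaf volume in $W^J(x)$. A measurable set is $\mu$-null if and only if it has zero volume in almost every leaf of $W^J$.
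\item There is a finite-dimensional space $\cP(x)\subset C^\infty(W^\chi(x))$, depending only on the leaf, such that evaluation is a proper embedding $W^\chi(x)\to\cP(x)^*$.
\item Let $\chi$ be an endpoint of $J$ and put $J'=J\setminus\{\chi\}$. There is a smooth submersion $p:W^J(x)\to W^\chi(x)$ fixing $W^\chi(x)$ pointwise. For $y\in W^J(x)\cap\Omega$, the fiber through $y$ is $W^{J'}(y)$, and $p:W^\chi(y)\to W^\chi(x)$ is a diffeomorphism pulling $\cP(x)$ back to $\cP(y)$.
\end{enumerate}
\end{prop}

We lift these objects to $\tilde V$. By (1), we may discard further null sets from $\Omega$ and keep all three properties.

Let $g$ be a frame at $x\in\Omega$ and let $y\in W^J(x)\cap\Omega$. Since $P_a\cap P_{a'}=N_JL$, there is a unique $n_g(y)\in N_J$ such that $g\,n_g(y)$ is a frame at $y$. For a single ray $\chi$, denote this measurable map by
\[
h_{x,g}:W^\chi(x)\to N_\chi .
\]
In the situation of (3), $N_{J'}$ is normal in $N_J$. Reducing modulo $N_{J'}$ gives, for $y\in W^{J'}(x)\cap\Omega$,
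\begin{equation}\label{hol}
h_{x,g}\circ p=h_{y,\,gn_g(y)}\quad\text{almost everywhere on }W^\chi(y).
\end{equation}

List the rays of an arc $J$ as $\chi_1,\dots,\chi_q$, in either of the two angular orders. By (1), (3) and induction, almost every $y\in W^J(x)$ is the end of a \emph{chain}
\begin{equation}\label{chain}
x=x_0,x_1,\dots,x_q=y,\qquad x_j\in W^{\chi_j}(x_{j-1})\cap\Omega .
\end{equation}
If $n_g(y)=n_1\cdots n_q$ with $n_j\in N_{\chi_j}$, then $gn_1\cdots n_j$ is a frame at $x_j$.

\subsection{Results from the literature}

The first is Ledrappier's invariance principle.

\begin{thm}[\cite{Le}; see also \cite{AV}]\label{led}
Consider a bounded invertible matrix cocycle, with bounded inverse, over an invertible probability-preserving map. Suppose that the map and the cocycle are measurable with respect to a generating $\sigma$-algebra $\mathcal B_0$, and that all Lyapunov exponents coincide. Then every invariant measure on the projective bundle that projects to the base measure has a $\mathcal B_0$-measurable disintegration.
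\end{thm}

The next three concern the homogeneous model. Let $Y_0$ be a connected finite cover of $\Gamma\backslash G$.

\begin{thm}\label{hom}
\leavevmode
\begin{enumerate}
\item \cite{KS1} Every H\"older $\R^m$-valued cocycle over a Weyl chamber flow is H\"older cohomologous to a linear map.
\item \cite{KM} Let $0\ne b\in\mathfrak a$ and $y\in Y_0$. Let $B$ be a neighborhood of $e$ in the horospherical subgroup whose orbits are expanded by $e^b$. Then for some $\delta>0$ and all large $t$, the set $yBe^{tb}$ is $e^{-\delta t}$-dense in $Y_0$.
\item \cite[Theorem 2.1]{KS2} Let $U_1,\dots,U_r$ be connected subgroups whose Lie algebras generate $\g$. A function on $Y_0$ whose derivatives of all orders along each $U_i$ exist and are continuous is $C^\infty$.
\end{enumerate}
\end{thm}

\section{The boundary maps are non-degenerate}\label{nondeg}

Call a measure on a real algebraic variety \emph{proper} if it vanishes on all proper algebraic subsets.

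\begin{lem}\label{proper}
For regular $a$, the image of volume under $\xi_a$ is proper. For regular $a\in\Pi$ and $x\in\Omega$, the image of leaf volume under $n_g:W^s_a(x)\to N_a$ is proper.
\end{lem}

\begin{proof}
Among irreducible algebraic subsets of positive measure, consider those of least dimension. Their pairwise intersections are null, so there are countably many, and $\pi_1V$ permutes them. By ergodicity, $\xi_a(x)$ lies in exactly one of them, say $Z(x)$, for almost every $x$.

The map $Z$ is an $\alpha$-invariant section of a flat bundle with discrete fiber. By (H) it is essentially constant along $W^s$ and $W^u$. It is then essentially constant in each product box, and hence on $\tilde V$. Its value is invariant under a Zariski dense group, so it is all of $G/P_a$.

For the second claim, note that $\xi_{-a}(y)=gn_g(y)P_{-a}$. By Pesin's absolute continuity theorem, the weak unstable manifolds of $\alpha(a)$ through a subset of $W^s_a(x)\cap\Omega$ of positive leaf volume fill a set of positive volume. The map $\xi_{-a}$ is constant on each of them, so the first claim applies.
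\end{proof}

The next statement is an analogue of simplicity of the Lyapunov spectrum for Zariski dense products of matrices; compare \cite{BV}.

\begin{prop}\label{reg}
$L=MA$.
\end{prop}

\begin{proof}
Let $\mathfrak s$ be the sum of the noncompact simple ideals of $\operatorname{Lie}L$. We must show that $\mathfrak s=0$, so suppose not. The bundle with fiber $\Ad(\eta(x))\mathfrak s$ has zero exponents. Since $\R^m$ is amenable, its projectivization carries an $\alpha$-invariant probability measure projecting to $\mu$. Reading the conditional measures in frames gives probability measures $\nu(x,g)$ on $\mathbb P\mathfrak s$ with $\nu(x,gl)=l^{-1}\nu(x,g)$ for $l\in L$.

This bundle is measurably isomorphic to the one with fiber
\[
\Ad(g)(\mathfrak s+\n_{a_0})/\Ad(g)\n_{a_0},
\]
which depends only on $\xi^-(x)$. Take a generating measurable partition $\zeta$ subordinate to $W^s$, with small atoms and $f\zeta(x)\subset\zeta(fx)$ \cite{LS}. Choose bases of this quotient that are constant on atoms and uniformly comparable to orthonormal ones. Theorem~\ref{led} applies with $\mathcal B_0$ generated by $\zeta$. Using invariance to pass from atoms to leaves, we get
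\[
\nu(y,gn_g(y))=\nu(x,g)
\]
for almost all $x$ and $y\in W^s(x)$. The same holds along $W^u$.

In a product box, fix a typical $(u_0,s_0)$ with frame $g$ and measure $\nu_0$. There are frames $gn^+(u)$ at $(u,s_0)$ and $gn^-(s)$ at $(u_0,s)$, with $n^\pm\in N^\pm$. Continuing to $(u,s)$ gives two frames, one in $gn^+N^-$ and one in $gn^-N^+$. In both the measure reads $\nu_0$. Therefore $\nu_0$ is fixed by the $L$-component of $(n^+)^{-1}n^-\in N^-LN^+$.

The stabilizer of $\nu_0$ is algebraic \cite[Theorem 3.2.4]{Z}. By Lemma~\ref{proper} and Fubini's theorem, the law of $(n^+(u),n^-(s))$ is proper. So the stabilizer contains this $L$-component for all $n^\pm$ near $e$. Expanding to second order, its Lie algebra contains every $[\g_\omega,\g_{-\omega}]$ with $\omega\neq0$. By \eqref{span} with $b=a_0$, it contains $\mathfrak s$.

By Furstenberg's lemma \cite[\S3.2]{Z}, a connected semisimple group without compact factors that preserves a probability measure on projective space fixes its support pointwise. Thus $\mathfrak s$ has a one-dimensional ideal, which is absurd.
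\end{proof}

\section{Smoothness along coarse Lyapunov leaves}\label{leaf}

In this section we prove the following.

\begin{prop}\label{smoothleaf}
For every ray, $\dim E^\chi\ge\dim N_\chi$. If equality holds, then for almost every $x$ the map $h_{x,g}$ agrees almost everywhere with a $C^\infty$ diffeomorphism $W^\chi(x)\to N_\chi$.
\end{prop}

Summing over rays and using Proposition~\ref{reg} gives \eqref{bound}.

Fix $\chi$, a point $x\in\Omega$ and a frame $g$. Put $U=N_\chi$ and $h=h_{x,g}$. Let $\mathcal H$ be the group of diffeomorphisms of $W^\chi(x)$ that preserve $\cP(x)$. By Proposition~\ref{nf}(2), it is the stabilizer in $\mathrm{GL}(\cP(x)^*)$ of a closed submanifold, so it is a Lie group acting smoothly. The subgroup
\[
\mathcal S=\{(\varphi,u)\in\mathcal H\times U:\ h\circ\varphi=u\,h\text{ almost everywhere}\}
\]
is closed, because $h\circ\varphi$ depends continuously on $\varphi$ for local convergence in measure.

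\begin{lem}\label{trans}
The identity component $\mathcal S^0$ projects onto $U$.
\end{lem}

\begin{proof}
Let $\mathcal T$ be the projection of $\mathcal S^0$. It is a connected Lie subgroup of a unipotent group, so it is algebraic. The projection of $\mathcal S$ is a countable union of cosets of $\mathcal T$.

Take a regular $a\in\Pi$ with $I(a)=\{\chi_1,\dots,\chi_q\}$ and $\chi=\chi_i$. Write $n\in N_a$ in the two orders,
\[
n=n_1\cdots n_q=n'_q\cdots n'_1,\qquad n_j,n_j'\in N_{\chi_j},
\]
and put $\Theta(n)=n_i(n_i')^{-1}$. This is a polynomial map $N_a\to U$.

For almost every $y\in W^s_a(x)$, consider the chain \eqref{chain}, and put $n=n_g(y)$. For $j\ne i$, apply Proposition~\ref{nf}(3) to the arc from $\chi_j$ to $\chi$. It gives a diffeomorphism $W^\chi(x_j)\to W^\chi(x_{j-1})$ that respects the spaces $\cP$ and satisfies \eqref{hol}. For $j=i$ the two leaves coincide, and the two maps $h$ differ by left multiplication by $n_i$. Composing, we get $\varphi:W^\chi(y)\to W^\chi(x)$ with
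\[
h\circ\varphi=n_i\,h_{y,gn}.
\]
The chain in the opposite order gives $\varphi'$ with $h\circ\varphi'=n'_i\,h_{y,gn}$. Hence $(\varphi\varphi'^{-1},\Theta(n))\in\mathcal S$.

It follows that one of countably many algebraic sets $\Theta^{-1}(u\mathcal T)$ has positive measure for the law of $n_g$. By Lemma~\ref{proper} it is all of $N_a$. As $\Theta(e)=e$, we conclude that $\Theta(N_a)\subset\mathcal T$.

Now take $0\ne b\in\Pi$ with $\chi(b)=0$. Then $\Lambda b\ne0$; this is where the drift hypothesis is essential. By \eqref{span}, $\operatorname{Lie}U$ is spanned by brackets $[Z,Z']$ with $Z\in\g_\omega$ and $Z'\in\g_{\omega'}$, where $\omega(b)>0>\omega'(b)$ and $(\omega+\omega')|_\Pi\in\chi$. Such $\omega,\omega'$ are linearly independent on $\Pi$. So we can choose $a$ on which both are negative, and $\chi$ lies strictly between their rays. Then
\[
\Theta(\exp sZ\,\exp sZ')=\exp\big(\pm s^2[Z,Z']+O(s^3)\big).
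\]
Thus $[Z,Z']\in\operatorname{Lie}\mathcal T$, and $\mathcal T=U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smoothleaf}]
After a change on a null set, $h$ is strictly $\mathcal S^0$-equivariant on an invariant conull set \cite[Proposition B.5]{Z}. It maps each orbit in this set submersively onto $U$. This proves the inequality.

If the dimensions agree, these orbits are open and $h$ is a local diffeomorphism on them. Moving the base point along the leaf changes $h$ by a left translation. So, by Proposition~\ref{nf}(1), for almost every $x$ there is $r(x)>0$ such that $h_{x,g}$ agrees almost everywhere with a smooth embedding on the leaf ball of radius $r(x)$.

Take $a$ contracting $W^\chi$. We have $h_{\alpha(na)x,g}\circ\alpha(na)=h_{x,g}$, and $r(\alpha(na)x)\not\to0$ by recurrence. Hence $h_{x,g}$ agrees almost everywhere with an injective local diffeomorphism of the whole leaf. It is onto by Lemma~\ref{trans}.
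\end{proof}

\section{The boundary maps are H\"older coordinates}\label{cont}

From now on assume equality in \eqref{bound}. Then Proposition~\ref{smoothleaf} gives diffeomorphisms for all rays. Put $d=\dim N^\pm=\dim E^s=\dim E^u$.

\subsection{Continuity}

\begin{prop}\label{holder}
The map $\eta:\tilde V\to G/MA$ agrees almost everywhere with a locally H\"older map.
\end{prop}

\begin{proof}
The maps $\Ad(g)\circ d_xh_{x,g}$ do not depend on $g$. Summing over rays gives measurable $\rho$-equivariant isomorphisms
\[
\iota_x:E^s(x)\to\Ad(g)\n_{a_0},\qquad\iota_x:E^u(x)\to\Ad(g)\n_{-a_0},
\]
with $\iota_{\alpha(t)x}\circ D\alpha(t)=\iota_x$.

Let $\mathsf W\subset\mathrm{Sym}^2(\wedge^d\g)$ be spanned by the $G$-orbit of the highest weight line $(\wedge^d\n_{a_0})^2$. This module is irreducible, and the Killing form induces a nondegenerate form $\langle\cdot,\cdot\rangle$ on it. The flag varieties $G/P^\pm$ embed in $\mathbb P\mathsf W$. Two flags are opposite exactly when their lines pair nontrivially, and $G/MA$ is the space of opposite pairs.

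Choose H\"older densities on $E^s$ and $E^u$ whose product with Haar measure on the orbits is $\mu$. The corresponding Jacobians satisfy $J^sJ^u=1$. Let $Q^-(x)\in\mathsf W$ be the square of the image under $\iota_x$ of a unit $d$-vector of $E^s(x)$. Define $Q^+$ from $E^u$ in the same way. Then $Q^\pm(x)$ spans the line $\xi^\pm(x)$, and
\begin{equation}\label{jac}
Q^-(\alpha(t)x)=J^s(t,x)^{-2}Q^-(x),\qquad Q^+(\alpha(t)x)=J^u(t,x)^{-2}Q^+(x).
\end{equation}
So $\langle Q^-,Q^+\rangle$ is an $\alpha$-invariant function on $V$. It equals a constant $c_0\ne0$ almost everywhere.

For typical $x$ and $y\in W^s(x)$, the vectors $Q^-(x)$ and $Q^-(y)$ are positively proportional. By \eqref{jac} and (H), their ratio is
\[
Q^-(y)/Q^-(x)=\lim_{n\to\infty}J^s(na_0,y)^2/J^s(na_0,x)^2 .
\]
This is the stable holonomy of a H\"older cocycle, so it is H\"older in $(x,y)$ on local leaves. The same holds for $Q^+$ along $W^u$. Hence in a product box we have almost everywhere
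\[
Q^-=r^-(u,s,t)\,q^-(u),\qquad Q^+=r^+(u,s,t)\,q^+(s),
\]
where $r^\pm$ are positive and H\"older and $q^\pm$ are measurable. Therefore
\begin{equation}\label{pair}
\langle q^-(u),q^+(s)\rangle=\frac{c_0}{r^-(u,s,t)\,r^+(u,s,t)} .
\end{equation}

By Lemma~\ref{proper}, the values of $q^+$ on any conull set span $\mathsf W$. Choose $(s_i,t_i)$ such that the $q^+(s_i)$ form a basis and \eqref{pair} holds at $(u,s_i,t_i)$ for almost every $u$. Then every coordinate of $q^-$ in the dual basis agrees almost everywhere with a H\"older function. By symmetry the same is true of $q^+$. The continuous versions satisfy \eqref{pair} everywhere. So they never vanish, and they define opposite flags at every point.
\end{proof}

We now use the continuous versions of $\eta$ and $Q^\pm$. Put
\[
\mathcal E=\{(x,g):x\in\tilde V,\ g\in\eta(x)\},\qquad\hat V=\pi_1V\backslash\mathcal E .
\]
Then $\hat V\to V$ is a H\"older principal $MA$-bundle, on which $\alpha$ acts by $(x,g)\mapsto(\alpha(t)x,g)$. Since $A$ is contractible, there is a compact $M$-subbundle $\cF\subset\hat V$. The maps $n_g:W^s(x)\to N^-$ are now defined everywhere and are jointly continuous.

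\subsection{Injectivity}

Write $d^s$ for stable leaf distance and $B_1(x)$ for the unit stable ball.

\begin{prop}\label{homeo}
For every $(x,g)\in\mathcal E$, the map $n_g:W^s(x)\to N^-$ is a locally bi-H\"older homeomorphism. The same holds for $n_g:W^u(x)\to N^+$.
\end{prop}

\begin{proof}
\textbf{Step 1:} There is $C$ such that for all $(x,g)\in\cF$ and all open $O\subset N^-$,
\begin{equation}\label{vol}
\operatorname{vol}\big(B_1(x)\cap n_g^{-1}O\big)\le C\operatorname{Haar}(O).
\end{equation}

Let $x$ be typical. By \eqref{hol}, $n_g$ carries the fibration $p$ of $W^J(x)$ to the fibration $N_J\to N_J/N_{J'}$, and it induces the diffeomorphism $h_{x,g}$ between the bases. Apply Fubini's theorem and induction on $J$. We find that $n_g$ is an almost everywhere bijection whose Jacobian at $y$ is $|\det(\Ad(gn_g(y))^{-1}\iota_y)|$. By continuity of $Q^-$, this is bounded below on $B_1(x)$, uniformly over $\cF$. This proves \eqref{vol} for typical $x$, and Fatou's lemma extends it to all $x$.

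\textbf{Step 2:} The map $n_g$ is not constant on any nontrivial continuum.

Suppose it is. We may assume that the continuum $\mathcal C$ is small and contains $x$, and that $(x,g)\in\cF$. Then $n_g=e$ on $\mathcal C$. For $y\in\mathcal C$ let $D_n(y)=f^nB_1(f^{-n}y)$. These sets have exponentially small diameter, so we can find exponentially many that are pairwise disjoint.

Define $H=H(y,n)\in\mathfrak a$ by $(f^{-n}y,ge^H)\in\cF$. Then $|H|=O(n)$, and $n_g(D_n(y))\subset e^HO_0e^{-H}$ for a fixed bounded open set $O_0$. By bounded distortion, \eqref{jac} and continuity of $Q^-$,
\[
\operatorname{vol}D_n(y)\asymp J^s(na_0,f^{-n}y)\asymp\det\big(\Ad e^H|_{\n_{a_0}}\big)\asymp\operatorname{Haar}(e^HO_0e^{-H}).
\]
By \eqref{vol}, only boundedly many of our disjoint sets can have $H$ in a given unit cube. So there are $O(n^k)$ of them, a contradiction.

\textbf{Step 3:} There is a ball $O_1$ about $e\in N^-$ such that
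\begin{equation}\label{near}
(x,g)\in\cF,\quad n_g(y)\in O_1\quad\Longrightarrow\quad d^s(x,y)\le1 .
\end{equation}

Let $(x,g)$ range over a compact subset of $\hat V$, and let $\epsilon>0$. By Step 2 and compactness, there is $\delta>0$ such that no stable path from $x$ that reaches distance $\epsilon$ has its $n_g$-image in the $\delta$-ball about $e$. For typical $x$, paths in $N_\chi$ lift to $W^\chi(x)$. So if $y\in W^\chi(x)$ and $n_g(y)$ is close to $e$, then $y$ is close to $x$, uniformly.

If now $y\in W^s(x)$ is typical and $n_g(y)$ is close to $e$, so are all its factors $n_j$. Apply the last statement to the successive legs of \eqref{chain}. This proves \eqref{near} for a dense set of triples $(x,g,y)$. Failure of \eqref{near} is an open condition, so it holds for all triples.

\textbf{Step 4:} Conclusion.

If $n_g(y)=n_g(y')$, then $\eta(y)=\eta(y')$. By \eqref{near}, $d^s(f^{-n}y,f^{-n}y')\le1$ for all $n$, so $y=y'$. By invariance of domain, $n_g$ is an open embedding. For $(x,g)\in\cF$, its image meets $O_1$ in a relatively closed set by \eqref{near}, so it contains $O_1$.

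Define $H_n$ by $(f^nx,ge^{H_n})\in\cF$. Since $f^n$ contracts $B_1(x)$, the sets $e^{-H_n}O_1e^{H_n}$ shrink to $e$. Hence the sets $e^{H_n}O_1e^{-H_n}$ exhaust $N^-$. They lie in the image of $n_g$, so $n_g$ is onto.

Finally, there is $C$ such that if $n_g(y)$ is within $e^{-Cn}$ of $e$, then \eqref{near} applies to $f^{-n}x$ and $f^{-n}y$. In that case $d^s(x,y)$ is exponentially small in $n$. So the inverse is H\"older.
\end{proof}

\section{Rigidity of the action}\label{rigid}

\subsection{The lattice}

By Proposition~\ref{homeo}, the groups $N^\pm$ act continuously on $\mathcal E$ by $(x,g)n=(n_g^{-1}(n),gn)$. These actions, and that of $MA$, commute with $\alpha$ and $\pi_1V$.

In a product box we have $\eta=(\xi^-(u),\xi^+(s))$, and both components are bi-H\"older open embeddings. So $(x,g)\mapsto g$ induces a local homeomorphism from the orbit space $\mathcal O=\R^m\backslash\mathcal E$ to $G$. It is a covering, because the preimage of the open set $gN^+N^-MA$ is the disjoint union of the sheets $oN^+N^-MA$ over the points $o$ above $g$.

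The space $\mathcal O$ has finitely many components, and each is a covering group $G'$ of $G$, with center $Z$. The stabilizer of a component in $\pi_1V$ acts on it by left translations, through a subgroup $\Delta<G'$. The components of
\[
Y=\R^m\backslash\hat V=\pi_1V\backslash\mathcal O
\]
are the spaces $\Delta\backslash G'$.

\begin{proof}[Proof of Theorem~\ref{gen}(2)]
For $(x,g)\in\cF$ define $c(t,x)\in\mathfrak a$ by $(\alpha(t)x,ge^{c(t,x)})\in\cF$. By Section~\ref{flat}, $c(t,x)=\Lambda t+o(|t|)$ for almost every $x$. Here $\Lambda$ is invertible, so $c(\cdot,x)$ is proper and onto. Thus almost every $\alpha$-orbit in $\hat V$ is closed and meets $\cF$.

The first property shows that the countable group $\Delta$ is closed, hence discrete. The second shows that the compact image of $\cF$ is dense in $Y$. So $\Delta$ is a cocompact lattice in $G'$.

Its image in the simple group $G$ is Zariski dense, hence discrete or dense. If it were dense, the dense subgroup $\Delta Z$ would normalize $\Delta$. Then $\Delta$ would be central, which is absurd. So $\rho(\pi_1V)$ is a cocompact lattice.
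\end{proof}

\subsection{A H\"older conjugacy}

Assume the hypothesis of Theorem~\ref{gen}(1). The group $\Delta Z$ is a lattice in $G'$, so it has property (T), even if $Z$ is infinite \cite[\S3.5]{BHV}. Its commutator subgroup therefore has finite index, and it lies in $\Delta$. Hence $Y$ is a finite cover of $\Gamma\backslash G$, and $X'=Y/M$ is a connected finite cover of $X_\Gamma$.

The actions of $\R^m$, $N^\pm$ and $MA$ together are transitive on $\hat V$, and all commute with $\alpha$. So all points of $\hat V$ have the same discrete stabilizer $S<\R^m$. Since $M$ acts freely on $Y$, the map $\hat V/M\to X'$ is a principal $\R^m/S$-bundle. It has H\"older local sections by Proposition~\ref{homeo}.

The torus $T=\operatorname{span}(S)/S$ acts freely on $V$. Indeed, the stabilizer of $x$ acts freely on the fiber of $\hat V/M$ over $x$ through a compact subgroup of $A$, so it is trivial. Since $S$ acts trivially on $\hat V$, the representation $\rho$ descends to $V/T$. We replace $V$ by $V/T$, and so assume that $S=0$.

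Choose a global H\"older section $\sigma:X'\to\hat V/M$. The formula
\[
\sigma(ze^H)=\alpha(\theta(H,z))\,\sigma(z)e^H
\]
defines a H\"older cocycle $\theta$. By Theorem~\ref{hom}(1) we may change $\sigma$ so that $\theta:\mathfrak a\to\R^m$ is linear. Then $\hat V/M\cong X'\times\R^m$, with $A$ acting by $(z,t)e^H=(ze^H,t-\theta H)$. This action is proper and has compact quotient $V$, so $\theta$ is an isomorphism. We use it to identify $\R^m$ with $\mathfrak a$, which makes $\Lambda$ the identity. Projecting $\sigma$ to $V$ gives a H\"older homeomorphism
\[
F:X'\to V,\qquad F(ze^H)=\alpha(H)F(z).
\]

We also regard $F$ as a map on a component $Y_0$ of $Y$. Each $y\in Y_0$ determines a frame $g$ at $F(y)$, and by construction $n_g(F(yn))=n$ for $n\in N_a$ and regular $a$. In particular, if $F(y)\in\Omega$, then $n\mapsto F(yn)$ is a bijection $N_a\to W^s_a(F(y))$ with continuous inverse. It is a homeomorphism by invariance of domain.

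\subsection{The conjugacy is smooth}

Let $b$ lie in the relative interior of a codimension-one face of the Weyl chamber of $a_0$. Use the plane $\Pi=\langle a_0,b\rangle$ in Sections~\ref{pesin} and~\ref{leaf}. Let $\chi\in I(a_0)$ be the ray vanishing at $b$, and put $U=N_\chi$. Then $U$ commutes with $e^b$.

\begin{lem}\label{subexp}
For all $l$ and $\epsilon>0$, the derivatives of order at most $l$ of $\alpha(tb)$ along $W^s$ are $O(e^{\epsilon t})$ as $t\to+\infty$, uniformly on $V$.
\end{lem}

\begin{proof}
Suppose that $\sup\|D\alpha(tb)|_{E^s}\|$ grows exponentially. Then some ergodic $\alpha(b)$-invariant measure has a positive exponent on $E^s$. Apply the unstable manifold theorem inside the leaves of $W^s$. It gives points $F(y)$ and $F(yn)$, with $e\ne n\in N^-$, whose leaf distance tends to $0$ under $\alpha(-tb)$. Then $e^{tb}ne^{-tb}\to e$. This is impossible, because $\omega(b)\le0$ for every weight of $N^-$.

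This proves the case $l=1$. The higher derivatives follow by induction from the chain rule, applied to the iterates of $\alpha(t_0b)$ with $t_0$ large.
\end{proof}

\begin{lem}\label{along}
The derivatives of $F$ of all orders along $U$ exist and are continuous.
\end{lem}

\begin{proof}
Put $a'=-b+\epsilon a_0$ with $\epsilon>0$ small. Then $\chi$ is an endpoint of $I(a')$, and $N_{a'}=N_{-b}U$. Fix $y\in Y_0$ such that $x=F(y)$ is typical. By Propositions~\ref{nf}(3) and~\ref{smoothleaf}, the map $\pi=h_{x,g}\circ p:W^s_{a'}(x)\to U$ is smooth. It satisfies $\pi(F(ynu))=u$ for $n\in N_{-b}$ and $u\in U$.

Extend $\pi$ smoothly from the local leaf to a neighborhood of $x$. We have $E^s(x)\cap T_xW^s_{a'}(x)=E^\chi(x)$. So there is a smooth $\R^{d-\dim U}$-valued map $\psi$, vanishing on the local leaf of $W^s_{a'}$, such that $\Psi=(\pi,\psi)$ has invertible derivative on $E^s(x)$. The restrictions of $\Psi$ to nearby plaques of $W^s$ are then uniformly smooth charts.

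For $n$ in a small neighborhood $B$ of $e\in N_{-b}$ and $u$ in a small ball $U_0\subset U$, the point $F(ynu)$ lies in the stable plaque of $F(yn)$, and $\Psi(F(ynu))=(u,0)$. Hence the maps $u\mapsto F(ynu)$, for $n\in B$, are bounded in every $C^l(U_0)$.

Embed $V$ in a Euclidean space, and let $z\in Y_0$ be arbitrary. By Theorem~\ref{hom}(2), for each large integer $t$ there is $n_t\in B$ such that $yn_te^{tb}$ is within $e^{-\delta t}$ of $z$. Put
\[
\varphi_t(u)=F(yn_te^{tb}u)=\alpha(tb)F(yn_tu).
\]
Since $F$ is H\"older, $|\varphi_t(u)-F(zu)|\le Ce^{-\delta't}$ on $U_0$, for some $\delta'>0$. By Lemma~\ref{subexp}, $\|\varphi_t\|_{C^{2l}}\le C_le^{\delta't/2}$. Interpolation gives
\[
\|\varphi_{t+1}-\varphi_t\|_{C^l}\le C_l'e^{-\delta't/4}.
\]
So $u\mapsto F(zu)$ is bounded in every $C^l(U_0)$, uniformly in $z$. The derivatives are continuous in $z$ by the Arzel\`a--Ascoli theorem.
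\end{proof}

\begin{proof}[Proof of Theorem~\ref{gen}(1)]
Apply Lemma~\ref{along} to all faces of the chambers of $a_0$ and $-a_0$. The Lie algebras of the resulting groups $U$ contain the root spaces of the simple roots and of their negatives, so they generate $\g$. By Theorem~\ref{hom}(3), $F$ is $C^\infty$.

The Jacobian of $F:X'\to V$ with respect to the invariant volumes is continuous and $A$-invariant, hence constant. It is nonzero by Sard's theorem. So the homeomorphism $F$ is a diffeomorphism.
\end{proof}

\subsection{Proofs of Theorems~\ref{main} and~\ref{cent}}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
The lattice $\Gamma$ is Zariski dense by Borel's theorem. If the drift rank is at least $2$, the dimension hypothesis forces equality in \eqref{bound}. Theorem~\ref{gen}(1) applies with $m=k$, so $T$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cent}]
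Call the action $\alpha$, and suppose that its drift rank is at least $2$. Its generating vector fields are $f$-invariant and bounded. So they lie in the center bundle of $f$, and they span it. Thus $\alpha$ and the suspension flow generate a volume-preserving Anosov $\R^{k+1}$-action on the mapping torus $V_f$.

The kernel of $\rho:\pi_1V\to\Gamma$ is the virtually abelian group $\pi_1(K/M)$. It is characteristic, because $\Gamma$ has no nontrivial amenable normal subgroup. By Mostow rigidity, $\mathrm{Out}(\Gamma)$ is finite. After replacing $f$ by a power, $\rho$ therefore extends to $\pi_1V_f$.

Theorem~\ref{gen}(1) now gives a circle $T$ such that $V_f/T$ is a Weyl chamber flow. This flow is mixing, so the projection $V_f\to S^1$ does not descend to $V_f/T$. Hence the generator of $T$ has a nonzero suspension component, and $f^n=\alpha(t)$ for some $n\ne0$ and $t\in\R^k$. So $\alpha$ is itself Anosov, and Theorem~\ref{main} completes the proof.
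\end{proof}

\appendix
\section{Polynomial functions on stable leaves}\label{app}

We prove Proposition~\ref{nf} by a linear version of the argument of \cite{KSa}. Fix an arc $J$ with $E^J\ne0$ and a regular $a\in\Pi$ with $J\subset I(a)$. In this appendix $f=\alpha(a)$, $x$ is a regular point and $x_n=f^nx$. Let $\kappa>0$ be the smallest contraction rate on $E^J$. On the local leaf at $x$, in graph coordinates, $f^n$ has $C^l$ norm $O(e^{-(\kappa-\epsilon)n})$, with a constant that varies slowly along orbits.

\textbf{Step 1:} The spaces of functions.

For $D>0$, let $\cP^J_{a,D}(x)$ consist of the $P\in C^\infty(W^J(x))$ such that
\begin{equation}\label{growth}
\|P\circ f^{-n}\|_{C^l(B(x_n,e^{-\epsilon n}))}=O(e^{(D+\epsilon)n})\qquad\text{for all }l\text{ and }\epsilon>0 .
\end{equation}
This space depends only on the leaf, and it is $\alpha$-equivariant. Fix $r$ with $r\kappa>D$. Taylor's formula gives the following, for small $\epsilon$.
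\begin{itemize}
\item[($*$)] If $R_n$ has zero $r$-jet at $x_n$, and has $C^{l+r+1}$ norm $O(e^{(D+\epsilon)n})$ on $B(x_n,e^{-\epsilon n})$, then $R_n\circ f^n\to0$ exponentially in $C^l$ on compact sets.
\end{itemize}

The cocycle on $r$-jets of functions along $W^J$ is a quotient of the cocycle on $r$-jets on $V$, so Oseledets' theorem applies to it. Its exponents are the sums of at most $r$ contraction rates of $E^J$. Let $\Sigma_x$ be the sum of its Oseledets spaces with exponent at most $D$.

We claim that taking $r$-jets is an isomorphism $\cP^J_{a,D}(x)\to\Sigma_x$. It is injective by ($*$). Given a jet in $\Sigma_x$, let $P_n$ be the polynomial in graph coordinates representing its image at $x_n$. Apply ($*$) to $R_n=P_{n+1}\circ f-P_n$. It shows that $P_n\circ f^n$ converges in $C^\infty$ on compact sets to a function with the given jet.

Starting the same series at $x_n$ gives \eqref{growth}. It also shows that the local $C^l$ norms of elements of $\cP^J_{a,D}(x_n)$ are bounded by their jet norms, up to a subexponential factor. The construction is measurable in $x$.

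\textbf{Step 2:} A single ray.

If $E^\chi=0$ there is nothing to prove. Otherwise let $J=\{\chi\}$, and let $D(a)$ be the largest rate of $a$ on $E^\chi$. Then $\Sigma_x$ does not depend on $a$, and we claim that $\cP(x):=\cP^\chi_{a,D(a)}(x)$ does not either. Suppose $P$ and $P'$ have the same jet and belong to the spaces for $a$ and $a'$. Consider the return times of the $a'$-orbit of $x$ to a set on which the norm comparison of Step 1 for $a$ is uniform. Along these times $P$ satisfies \eqref{growth} for $a'$, so $P=P'$ by ($*$).

Let $\ev$ denote evaluation, and give $\cP(x_n)$ the jet norm. The space $\Sigma_{x_n}$ maps onto the cotangent space, with a right inverse of subexponential norm. So for large $n$, $\ev$ is an embedding on $B(x_n,e^{-\epsilon n})$, and there
\[
|\ev z-\ev z'|\ge e^{-\epsilon n}d(z,z').
\]
Every compact part of the leaf is eventually mapped into these balls, so $\ev$ is an injective immersion.

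To prove that it is proper, note that functions vanishing at the base point have exponents at least $\kappa$. If $\ev w$ lies in a fixed bounded set, then $|\ev f^nw-\ev x_n|\le Ce^{-(\kappa-\epsilon)n}$. Let $n$ be the last time at which $f^nw\notin B(x_n,e^{-2\epsilon n})$. If $n$ is large, then $f^nw\in B(x_n,e^{-\epsilon n})$, so $e^{-3\epsilon n}\le Ce^{-(\kappa-\epsilon)n}$. This bounds $n$, and so $w$ lies in a fixed compact set. This proves (2).

\textbf{Step 3:} Arcs.

We prove (1) and (3) by successively deleting endpoints. For $J=I(a)$, statement (1) is absolute continuity of stable manifolds \cite{BP}. Suppose that (1) holds for $J$, and let $\chi$ be an endpoint with $E^\chi\ne0$. Choose $a$ so close to $\ker\chi$ that every rate on $E^{J'}$ exceeds $D=D(a)$.

Let $y\in W^J(x)$ be regular. By \eqref{growth} and the mean value theorem, elements of $\cP^J_{a,D}$ are constant on $W^{J'}(y)$. Restriction $\cP^J_{a,D}\to\cP(y)$ is an isomorphism, because the kernel of restriction on jets has only exponents greater than $D$. So the evaluation map $\ev^J$ of $\cP^J_{a,D}$ is a proper embedding on $W^\chi(y)$.

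On $B(y_n,e^{-\epsilon n})$, suitable $\dim E^\chi$ of these functions form a submersion with subexponential bounds. Its fibers are graphs transverse to $W^\chi(y_n)$. For any regular $z\in W^J(x)$, the point $z_n$ is exponentially close to $y_n$, and its local leaf of $W^{J'}$ is an open piece of a fiber, of subexponential size. It follows that $W^{J'}(z)$ meets $W^\chi(y)$, and that it is the whole fiber of $\ev^J$ through $z$.

Regular points are dense in $W^J(x)$, and $\ev^J(W^\chi(y))$ is closed. Hence $\ev^J(W^J(x))=\ev^J(W^\chi(y))$ for every regular $y$. The map
\[
p=\big(\ev^J|_{W^\chi(x)}\big)^{-1}\circ\ev^J
\]
then has all the properties in (3). Fubini's theorem for $p$ gives (1) for $J'$, for almost every $x$.

Finally, remove from the regular set the points at which one of these statements fails. Then remove the points one of whose leaves meets the removed set in positive volume, and repeat countably often. What remains is $\Omega$. \qed

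\end{document}
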